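# Spherical cubes in almost linear time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a deterministic tiling of $\mathbb R^d$ by integer translates of a set with surface area $O(\sqrt d)$. The tile containing a given point can be found in $d^{1+o(1)}$ operations. Previous tilings with surface area of this optimal order needed exponential time. This answers the main open question of Hopkins, Impagliazzo, Kane, Liu and Ye, and gives replicable mean estimation with optimal sample complexity in linear time. The construction combines the convolution sampling of rank-one tensors due to Swartworth and Woodruff with a new sparsifier that almost never stretches Hellinger distance in mean square.

## 1. Introduction

### Previous results

A set that tiles $\mathbb R^d$ by $\mathbb Z^d$ has surface area $\Omega(\sqrt d)$, by the isoperimetric inequality. The cube has area $2d$.

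Kindler, O'Donnell, Rao and Wigderson [KORW], building on Raz [R], proved that there are "spherical cubes" of area at most $4\pi\sqrt d$. They also gave a random rounding to a nearby integer point that separates $x$ and $y$ with probability at most $2\pi\|x-y\|_2$. Evaluating it takes exponential time. Randomly shifted cubes are efficient, but lose a factor of order $\sqrt d$.

Hopkins, Impagliazzo, Kane, Liu and Ye [HIKLY] proved that efficient low-area tilings are equivalent to efficient replicable mean estimation. Their main open question is whether a tiling of optimal area can have a polynomial-time membership oracle, even if some of space is left uncovered.

The best efficient tiling they identify, due to Micciancio [M], improves on cubes by less than a logarithmic factor. Accordingly, $\rho$-replicable mean estimation to $\ell_2$ error $\alpha$ has sample complexity $\Theta(d^2/(\alpha\rho)^2)$, while the best polynomial-time bound was
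$$O\!\left(\frac{d^3}{\alpha^2\rho^2}\cdot\frac{\log\log d}{\log d}\right).$$

For convex integer tiles, Naor and Regev [NR] obtained area $d^{1/2+o(1)}$, and Novaga and Song [NS] recently obtained $O(\sqrt{d\log d})$. Both use Voronoi cells of high-dimensional lattices. The oracle in [NS] performs approximate optimization over the tile, which does not locate the tile containing a point. I know of no earlier efficient tiling that improves on cubes by a polynomial factor.

### New results

We count arithmetic operations, comparisons, floors and evaluations of elementary functions. Section 8 treats finite precision. Surface area means perimeter in the usual measure-theoretic sense. For $d\ge2$ and $0<\varepsilon\le1$, the letter $L$ denotes a quantity bounded by
$$\exp\big(O(\sqrt{(\log d)/\varepsilon})\big).$$

**Theorem 1 (rounding).** There are maps $R_\sigma:\mathbb R^d\to\mathbb Z^d$, indexed by seeds $\sigma\in[0,1)^s$ with $s\le L$, and computable in $dL$ operations in the worst case. They satisfy $\|R_\sigma(x)-x\|_\infty<1$ and $R_\sigma(x+z)=R_\sigma(x)+z$ for $z\in\mathbb Z^d$. For uniform $\sigma$ and all $x,y$,
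$$\Pr[R_\sigma(x)\ne R_\sigma(y)]\le 2\pi e^{\varepsilon}\|x-y\|_2 .$$

**Theorem 2 (an explicit spherical cube).** There is a set $K\subset[-\frac12,1)^d$ of surface area at most $(4\pi+o(1))\sqrt d$ whose integer translates partition $\mathbb R^d$. A deterministic algorithm finds the translate containing a given point in $d^{1+o(1)}$ operations.

Shrinking by the factor $\lceil2\sqrt d\rceil$ gives cells of diameter at most 1 and area $O(d)$ per unit volume. This is the tiling requested in [HIKLY], with no space uncovered.

An algorithm is *$\rho$-replicable* if two runs on independent samples, with the same internal randomness, give identical outputs with probability at least $1-\rho$ [ILPS].

**Theorem 3 (replicable estimation).** Let $p\in[2,\infty]$ and $\alpha,\rho,\delta\in(0,1)$. For distributions on $\mathbb R^d$ whose coordinates have variance at most 1, there is a $\rho$-replicable mean estimator with $\ell_p$ error at most $\alpha$ with probability at least $1-\delta$. It uses
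$$n=O\!\left(\frac{d^{2/p}}{\alpha^2}\Big(\frac d{\rho^2}+\log\frac1\delta\Big)\right)$$
samples and $O(nd)$ operations.

For $\delta\ge e^{-d/\rho^2}$, this matches the lower bounds of [HIKLY]: up to a constant for $p=2$, and up to logarithms for $p=\infty$. The latter case includes estimating $d$ coins and answering $d$ nonadaptive statistical queries.

All three theorems come from one sampler. For probability vectors, write $\angle(p,q)=\arccos\sum_t\sqrt{p(t)q(t)}$.

**Theorem 4 (correlated sampling).** Given $p_1,\dots,p_d$ on an alphabet of size $q$, one can sample exactly from $\bigotimes_i p_i$ in $dL\,q^{O(1)}$ operations so that the following holds. Runs on $(p_i)$ and $(p_i')$ with the same randomness disagree with probability at most
$$2e^\varepsilon\Big(\sum_i\angle(p_i,p_i')^2\Big)^{1/2}.$$

Our tile is not claimed to be convex or connected. Micciancio's version of the question, which asks for a lattice Voronoi cell, is not settled here. The constants in $L$ are large.

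### Method

A product distribution is a rank-one tensor. Sampling its coordinates separately is what produces cubes.

Swartworth and Woodruff [SW] met a similar obstacle in tensor sketching. They replaced rectangular samples by sets
$$\{(i,j):h_1(i)+h_2(j)\in T\}.$$
These samples are pairwise independent, so they isolate entries, and their masses are computed by a convolution. We take such a sample at every node of a binary tree over the coordinates. Convolution passes short labels up the tree, and isolation lets us decode them on the way down. Related trees appear in tensor sketching [A+] and sequential Monte Carlo [L+].

As [SW] observe for their sketches, a constant loss per level becomes a polynomial loss overall. Our new ingredient is a way to choose and weight a set $T$ of $k$ labels that loses only a factor $1+O(1/\log^2k)$. It is bottom-$k$ sampling [CK], weighted by a near-extremizer of Hardy's inequality. Thus $k=\exp(O(\sqrt{\log d}))$ suffices for all $\log d$ levels together.

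The use of squared sines and of Hellinger tensorization comes from [R, KORW].

## 2. Preliminaries

The quantity $\angle(p,q)$ is the angle between the unit vectors $\sqrt p$ and $\sqrt q$. It has three standard properties.

* **(A1)** $\|p-q\|_1\le2\|\sqrt p-\sqrt q\|_2\le2\angle(p,q)$.
* **(A2)** Pushing $p$ and $q$ forward under the same map does not increase their angle.
* **(A3)** $\angle(p\otimes q,p'\otimes q')^2\le\angle(p,p')^2+\angle(q,q')^2$.

The first two follow from Cauchy–Schwarz. For (A3), take constant-speed great-circle arcs $a,b$ joining the respective square roots. The velocity of $a\otimes b$ is the orthogonal sum $\dot a\otimes b+a\otimes\dot b$.

Given independent mean-one exponentials $E_t$, the *race* for $p$ outputs $\arg\min_t E_t/p(t)$. The next lemma is known; see [AS].

**Lemma 5.** The winner has law $p$. Races for $p$ and $q$ using the same exponentials disagree with probability at most $\|p-q\|_1$.

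*Proof.* If $p(t),q(t)>0$, integrating over $E_t$ shows that $t$ wins both races with probability
$$\Big(\sum_s\max\Big\{\frac{p(s)}{p(t)},\frac{q(s)}{q(t)}\Big\}\Big)^{-1}\ge\frac{\min\{p(t),q(t)\}}{\sum_s\max\{p(s),q(s)\}}.$$
Taking $q=p$ gives the first claim. Summing over $t$ gives agreement probability at least $(1-\tau)/(1+\tau)\ge1-2\tau$, where $\tau=\|p-q\|_1/2$. ∎

## 3. A stable sparsifier

Fix $0<\omega\le\frac12$, put $B=e^{\pi/\omega}$, and fix an integer $k\ge B^4+1$. Note that $B\ge500$ and $B\ge4\omega^{-4}$.

**Lemma 6.** There is an explicit continuous, nonincreasing, piecewise linear function $f$ on $[0,1]$, with at most $B$ pieces and slopes of size $B^{O(1)}$, such that
$$f(1)=0,\qquad \frac{1-u}B\le f(u)\le\sqrt B,\qquad\int_0^1f^2=1,$$
$$A:=\int_0^1u^2f'(u)^2\,du\le\frac14+4\omega^2 .$$

*Proof.* Let $F(t)=e^{t/2}\sin\omega t$ up to its first positive critical point $T\in(\pi/2\omega,\pi/\omega)$, and let $F(t)=F(T)$ afterwards. On $[0,T]$,
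$$(e^{-t}F')'=-(\tfrac14+\omega^2)e^{-t}F.$$
Multiply by $F$ and integrate by parts, using $F(0)=F'(T)=0$. For $f_0(u)=F(\ln(1/u))$ this gives
$$\int_0^1u^2f_0'^2=\int_0^Te^{-t}F'^2\le(\tfrac14+\omega^2)\int_0^1f_0^2.$$
Also $\int f_0^2\ge\int_0^{\pi/2\omega}\sin^2\omega t\,dt=\pi/4\omega$, and $(2\omega/\pi)(1-u)\le f_0(u)\le\sqrt B$.

Let $f_1$ interpolate $f_0$ linearly at the knots $e^{-j\omega^2}$, for $0\le j\le\lceil T/\omega^2\rceil$. Below the last knot, let it equal the constant $f_0$. Jensen's inequality on each piece gives
$$\int u^2f_1'^2\le e^{2\omega^2}\int u^2f_0'^2.$$
Monotonicity gives $f_1(u)\ge f_0(e^{\omega^2}u)$, where $f_0=0$ beyond 1. Hence $\int f_1^2\ge e^{-\omega^2}\int f_0^2\ge1$. The pointwise bounds on $f_0$ also hold for $f_1$.

Set $f=f_1/\|f_1\|_2$. Its pointwise bounds follow from $1\le\|f_1\|_2\le\sqrt B$ and $2\omega/\pi\ge B^{-1/2}$. Finally,
$$A\le e^{3\omega^2}(\tfrac14+\omega^2)\le\tfrac14+4\omega^2.\qquad∎$$

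**Lemma 7.** If $Y=\sum_{j=1}^{k-1}f(u_j)^2$ with independent uniform $u_j$, then $k\,\mathbb E[1/Y]\le1+2\omega^2$.

*Proof.* Put $n=k-1\ge B^4$. Since $Y\ge B^{-2}\max_j(1-u_j)^2$, we have $\mathbb EY^{-2}\le B^4n/(n-4)\le2B^4$. Hoeffding's inequality gives
$$\Pr[Y<(1-\omega^2)n]\le e^{-2n\omega^4/B^2}\le e^{-2n/B^3}.$$
Applying Cauchy–Schwarz on this event,
$$k\,\mathbb E\frac1Y\le\frac{1+1/n}{1-\omega^2}+3nB^2e^{-n/B^3}\le1+\tfrac43\omega^2+2B^{-4}+3B^6e^{-B}.$$
The last two terms sum to at most $1/B\le\omega^2/4$. ∎

**The sparsifier.** Give each label $t$ independent mean-one exponentials $E_{t,1},\dots,E_{t,k+1}$, called *clocks*. For a finitely supported probability vector $c$, give each $t$ in its support the *scores*
$$s_{t,i}=\frac{E_{t,1}+\dots+E_{t,i}}{c(t)},\qquad 1\le i\le k+1.$$
Let $s_1<\dots<s_{k+1}$ be the smallest scores overall, and let $t_1,\dots,t_{k+1}$ be their labels. Define
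$$u_j=\frac{s_j}{s_{k+1}},\qquad Z=\sum_{j\le k}f(u_j)^2,\qquad S(c)=\frac1Z\sum_{j\le k}f(u_j)^2\,\delta_{t_j}.$$
Thus $S(c)$ is a probability vector supported on at most $k$ points of $\operatorname{supp}c$.

**Lemma 8 (main lemma).** We have $\mathbb ES(c)=c$. If the same clocks are used for $c$ and $c'$, then
$$\mathbb E\,\angle(S(c),S(c'))^2\le(1+50\omega^2)\,\angle(c,c')^2.$$

*Proof.* The scores of $t$ are the first $k+1$ arrivals of a Poisson process of rate $c(t)$. The superposition of these processes has rate one. Therefore:

* the labels $t_1,\dots,t_{k+1}$ are i.i.d. with law $c$, independently of $s_1,\dots,s_{k+1}$;
* $u_1,\dots,u_k$ are the order statistics of $k$ independent uniforms.

The first fact gives $\mathbb ES(c)=c$.

Let $\theta=\angle(c,c')>0$. Let $\sqrt{c_r}$, for $0\le r\le\theta$, be the unit-speed arc from $\sqrt c$ to $\sqrt{c'}$. For $0<r<\theta$, the vector $c_r$ is positive on the union of the two supports. There $\xi(t)=\frac d{dr}\ln c_r(t)$ satisfies
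$$\sum_tc_r(t)\xi(t)=0,\qquad\sum_tc_r(t)\xi(t)^2=4.\tag{1}$$

Extend $f$ by zero beyond 1, and fix $\eta>0$. Let $v(r)$ have the coordinates $f(s_{t,i}/s_{k+1})$, computed from $c_r$, and one extra coordinate $\sqrt\eta$. The unit vector $\hat v=v/\|v\|$ is continuous on $[0,\theta]$ and locally Lipschitz in the interior.

Fix an interior $r$. Almost surely no scores tie and no $u_j$ with $j\le k$ is a knot, so $v$ is differentiable at $r$. Write $\xi_j=\xi(t_j)$. Then $\frac d{dr}\ln u_j=\xi_{k+1}-\xi_j$.

Normalization removes the component of $\dot v$ along $v$. Hence, for every scalar $\kappa$,
$$\Big\|\frac{d\hat v}{dr}\Big\|^2\le\frac{\|\dot v+\kappa v\|^2}{Z+\eta}.$$
Choose $\kappa=\xi_{k+1}/2$. The only possibly nonzero coordinates of $\dot v+\kappa v$ are $\xi_{k+1}\sqrt\eta/2$ and
$$-\xi_j\,u_jf'(u_j)+\xi_{k+1}\big(u_jf'(u_j)+\tfrac12f(u_j)\big),\qquad j\le k.$$
Condition on $s_1,\dots,s_{k+1}$ and average over the labels. By independence and (1), the cross terms vanish. So
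$$\mathbb E\Big\|\frac{d\hat v}{dr}\Big\|^2\le\mathbb E\,\frac{4\sum_{j\le k}J(u_j)+\eta}{Z},\qquad J=(uf')^2+(uf'+\tfrac12f)^2 .$$

Integration by parts gives $\int uff'=-\frac12$. Therefore $4\int J=8A-1\le1+32\omega^2$.

The last expectation is symmetric in the $u_j$, so we may treat them as independent uniforms. In the $j$th summand, drop $f(u_j)^2$ from the denominator. Numerator and denominator become independent, and Lemma 7 gives
$$\mathbb E\Big\|\frac{d\hat v}{dr}\Big\|^2\le(1+32\omega^2)(1+2\omega^2)+\eta\le1+50\omega^2+\eta .$$

The angle between $\hat v(0)$ and $\hat v(\theta)$ is at most the length of the path. By Cauchy–Schwarz and Fubini, its mean square is at most $(1+50\omega^2+\eta)\theta^2$.

Let $\eta\to0$, noting that $Z>0$ almost surely at both endpoints. Finally, merge the coordinates with the same label and apply (A2). ∎

## 4. The sampler

Pad the input with point masses so that it has $D=2^H$ coordinates, where $d\le D<2d$. Set
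$$\omega=\sqrt{\frac{\varepsilon}{50H}},\qquad k=\max\{q,\lceil B^4\rceil+1\},\qquad N=\Big\lceil\frac{8k^2D}{\varepsilon}\Big\rceil.$$
Labels are elements of $\mathbb Z_N$. Each node $v$ of a complete binary tree holds a probability vector $\mu_v$ on at most $k$ labels. Leaf $i$ holds $p_i$. Leaves have height 0, and the root is $o$.

**Upward pass.** At a node $v$ with children $v_1,v_2$, take random functions $h_1,h_2:\mathbb Z_N\to\mathbb Z_N$ and compute
$$w_v=\mu_{v_1}\otimes\mu_{v_2},\qquad c_v(t)=\sum_{h_1(i)+h_2(j)=t}w_v(i,j),\qquad\mu_v=S(c_v).$$
The middle step is the hashed convolution of [SW]. Call $\{(i,j):h_1(i)+h_2(j)=t\}$ the *fibre* of $t$. Write $w_v(\cdot\mid t)$ for $w_v$ conditioned on that fibre.

**Downward pass.** Choose the root label $\ell_o$ by a race for $\mu_o$. Given $\ell_v$, choose $(\ell_{v_1},\ell_{v_2})$ by a race for $w_v(\cdot\mid\ell_v)$. Output the leaf labels.

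Break ties in a fixed order. In the null event of a division by zero, output a most likely label at each leaf. The output always lies in the support of the input.

**Randomness.** Each internal node uses four tables of uniform numbers: two for hashing, one for clocks and one for its race. The race for $\ell_o$ has a separate table. An entry $U$ is converted to a hash value $\lfloor NU\rfloor$ or an exponential $-\ln(1-U)$.

Number the keys of each table by nonnegative integers below $M=N^2(k+1)$. Put $m=2k^2(k+1)$, and implement the table as
$$U(z)=\sum_{e=0}^{m-1}\sigma_ez^e\bmod1,$$
with independent uniform $\sigma_e\in[0,1)$. Any $m$ entries are independent and uniform, because a nonsingular integer matrix, here a Vandermonde matrix, preserves Haar measure on the torus.

Over two runs, a node reads at most $m$ entries of each table. Their positions are determined by the inputs and the other tables. So Lemmas 5 and 8 apply exactly at each node.

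In *private mode*, all nodes have independent tables. In *shared mode*, nodes of equal height use the same tables, and different heights are independent. Shared mode needs only $O(mH)$ seed coordinates. Both modes take $Dk^{O(1)}$ operations.

**Proposition 9.** Run the sampler with the same tables on leaf vectors $(p_i)$ and $(p_i')$, each supported on at most $k$ labels. Put $\Theta^2=\sum_i\angle(p_i,p_i')^2$. In either mode,
$$\mathbb E\,\angle(\mu_o,\mu_o')^2\le e^\varepsilon\Theta^2,\tag{2}$$
$$\Pr[\text{outputs differ}]\le\mathbb E\|\mu_o-\mu_o'\|_1+\varepsilon e^{\varepsilon/2}\Theta\le2e^\varepsilon\Theta.\tag{3}$$
These bounds also hold for shorter trees with the same parameters. In private mode, the output has law $\bigotimes_ip_i$.

*Proof.* Let $\mathcal F_h$ be generated by the hash and clock tables at heights at most $h$.

*Angles.* Let $v$ have height $h$. Condition on $\mathcal F_{h-1}$ and the hashes at $v$. Lemma 8, (A2) and (A3) give
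$$\mathbb E\angle(\mu_v,\mu_v')^2\le(1+50\omega^2)\sum_{i=1,2}\mathbb E\angle(\mu_{v_i},\mu_{v_i}')^2.$$
This does not require independence between siblings. Since $(1+50\omega^2)^H\le e^\varepsilon$, induction proves (2). Together with (A1) and (A3), it also gives
$$\mathbb E\|w_v-w_v'\|_1\le2e^{\varepsilon/2}\Theta.\tag{4}$$

*Marginals.* We claim that for $v$ of height $h$, the label $\ell_v$ has law $\mu_v$ conditionally on $\mathcal F_h$. This holds at the root.

Suppose it holds at $v$. The race table at $v$ is independent of $(\mathcal F_h,\ell_v)$. So, given $\mathcal F_h$, the children's labels have law $\sum_t\mu_v(t)w_v(\cdot\mid t)$. Averaging over the clocks of height $h$ replaces $\mu_v$ by $c_v$, and this law becomes $w_v=\mu_{v_1}\otimes\mu_{v_2}$. This proves the claim for the children.

In private mode, these races and averages are independent across nodes. The same induction then shows that the labels at height $h$ have joint conditional law $\bigotimes_v\mu_v$. Taking $h=0$ gives the law of the output.

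*Disagreement.* If the outputs differ, then either $\ell_o\ne\ell_o'$ or some internal node *splits*. A node $v$ splits if $\ell_v=\ell_v'$ but the two runs choose different pairs there. By Lemma 5, the root labels differ with probability at most $\mathbb E\|\mu_o-\mu_o'\|_1$.

By the claim and Lemma 5,
$$\Pr[v\text{ splits}]\le\mathbb E\sum_{t:\ c_v(t),\,c_v'(t)>0}\mu_v(t)\,\|w_v(\cdot\mid t)-w_v'(\cdot\mid t)\|_1 .$$
Averaging over the clocks at $v$ again replaces $\mu_v(t)$ by $c_v(t)$. The resulting term for $t$ is at most
$$\sum_{z\in\text{fibre}(t)}|w_v(z)-w_v'(z)|+|c_v(t)-c_v'(t)|\le2\sum_{z\in\text{fibre}(t)}|w_v(z)-w_v'(z)|.$$
Moreover, the term is zero if the fibre contains only one point of $\Omega=\operatorname{supp}w_v\cup\operatorname{supp}w_v'$.

Given $\mathcal F_{h-1}$, two distinct points of $\Omega$ share a fibre with probability $1/N$. Since $|\Omega|\le2k^2$, each point fails to be isolated with probability at most $2k^2/N$. By (4),
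$$\Pr[v\text{ splits}]\le\frac{4k^2}N\,\mathbb E\|w_v-w_v'\|_1\le\frac{\varepsilon e^{\varepsilon/2}\Theta}D.$$
Summing over $v$ proves the first inequality in (3). The second follows from (2), (A1) and $(2+\varepsilon)e^{\varepsilon/2}\le2e^\varepsilon$. ∎

Private mode proves Theorem 4. From now on we use shared mode with $q=2$.

## 5. Proof of Theorem 1

Given $x$, run the sampler on the distributions
$$p_i=(\cos^2\pi x_i,\ \sin^2\pi x_i)\quad\text{on }\{0,1\}.$$
Define
$$R_\sigma(x)_i=\begin{cases}\lfloor x_i+\frac12\rfloor&\text{if }\ell_i=0,\\ \lfloor x_i\rfloor&\text{if }\ell_i=1.\end{cases}$$
Then $x-R_\sigma(x)\in[-\frac12,1)^d$. The $p_i$ are periodic, so $R_\sigma$ commutes with integer translations. For inputs $x$ and $y$, we have $\Theta\le\pi\|x-y\|_2$.

Each of the two rounding rules has weight zero exactly where it jumps. So if $x$ and $y$ lie in a common closed cube of the grid $(\frac12\mathbb Z)^d$, equal labels give equal roundings. For such pairs, (3) gives the theorem.

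For general $x,y$, cut the segment between them at the grid hyperplanes and add the bounds for the pieces. ∎

## 6. Proof of Theorem 2

We read the seed from a few coordinates of the point being rounded. This requires only a crude bound on sensitivity to the seed.

**Lemma 10.** There is an explicit $\Lambda$ with $\log\Lambda\le L$ such that, for every $x$, every seed coordinate $j$ and every $\tau>0$,
$$\Pr_\sigma[R_\sigma(x)\ne R_{\sigma+\tau e_j}(x)]\le\Lambda\tau.$$
Seeds are added modulo 1.

*Proof.* Only one table changes. Each of its entries moves around the circle by a deterministic amount of at most $\Delta=M^m\tau$. Recall that the entries read at any one node are independent and uniform.

*A hash table.* Each hash value read changes with probability at most $N\Delta$. If none changes, the output is unchanged.

*A race table.* Move the entries used in a race one at a time. With the others fixed, the winner changes at no more than two points of the circle. So each move changes the winner with probability at most $2\Delta$.

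*The clock table of height $h$.* The vectors $c_v$ at this height are unchanged. Fix a node and vary one of its clocks $E$. Every score is affine in $E$.

Cut the range of $E$ wherever two scores cross or their ratio crosses a knot of $f$. There are $k^{O(1)}$ cuts. Between cuts, each $s_{k+1}f(u_j)$ is affine in $E$. Thus each $\mu_v(t)$ is a ratio of quadratics, with at most three intervals of monotonicity.

It follows that $\sqrt{\mu_v(t)}\in[0,1]$ has total variation $k^{O(1)}$ as the table entry goes around the circle. A shift by at most $\Delta$ therefore changes it by at most $k^{O(1)}\Delta$ in expectation. Move the entries one at a time and use $\angle(\mu,\mu')\le\frac\pi2\|\sqrt\mu-\sqrt{\mu'}\|_1$. This gives
$$\mathbb E\angle(\mu_v,\mu_v')\le k^{O(1)}\Delta.$$

Now condition on $\mathcal F_h$ and apply (3) to the tree whose leaves are the nodes of height $h$. Their labels differ with overall probability at most $Dk^{O(1)}\Delta$. If they agree, the rest of the downward pass is identical.

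Union bounds in the three cases give $\Lambda=M^mN^{O(1)}$. ∎

**The tile.** Take $d$ large, using the cube for the remaining small $d$. Put
$$\varepsilon=(\log d)^{-1/2},\qquad b=\lceil\log_2\Lambda\rceil,\qquad r=s(b+1),\qquad n=d-r.$$
Then $L$ and $r$ are $d^{o(1)}$. Use $R_\sigma$ on $\mathbb R^n$, padding the unused leaves.

Split $y\in[0,1)^r$ into $s$ blocks of length $b+1$. Each block defines one seed coordinate,
$$\sum_{i=1}^b2^{-i}\,\mathbf 1[y_i\ge\tfrac12]+2^{-b}y_{b+1}.$$
If $y$ is uniform, so is the resulting seed $\sigma(y)$. Define
$$K=\{(x,y)\in\mathbb R^n\times[0,1)^r:R_{\sigma(y)}(x)=0\}.$$
An arbitrary point $(x,y)$ lies in exactly one integer translate of $K$, namely the translate by
$$\big(R_{\sigma(y-\lfloor y\rfloor)}(x),\ \lfloor y\rfloor\big).$$
This vector is computed deterministically in $d^{1+o(1)}$ operations.

**Its surface area.** We use standard facts about sets of finite perimeter [AFP]. The variation $V_g$ of $\mathbf 1_K$ in direction $g$ satisfies
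$$V_g\le\liminf_{\tau\downarrow0}\frac{\operatorname{vol}(K\triangle(K-\tau g))}\tau.$$
If it is finite in all coordinate directions, then $K$ has finite perimeter and $V_g=\int_{\partial^*K}|\langle\nu,g\rangle|$, where $\nu$ is the unit normal.

Since $1\le\|\nu_x\|_2+\|\nu_y\|_1$, a standard Gaussian $g\in\mathbb R^n$ gives
$$\operatorname{area}(K)\le\sqrt{\pi/2}\;\mathbb E_gV_{(g,0)}+\sum_{j=1}^rV_{(0,e_j)}.\tag{5}$$

*The $y$ directions.* Every slice of $K$ at fixed $y\in[0,1)^r$ has volume 1. The faces $y_j=0$ and $y_j=1$ therefore contribute 2 in total. A coordinate that supplies a bit contributes at most 2 more, at $y_j=\frac12$. The last coordinate of a block contributes at most $2\Lambda2^{-b}\le2$ more, by Lemma 10. So the sum in (5) is at most $4r=o(\sqrt d)$.

*The $x$ directions.* Below, $\mathbb E$ and $\Pr$ refer to uniform $\sigma$ and uniform $x\in[0,1)^n$. Because $R_\sigma$ commutes with integer translations,
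$$\operatorname{vol}\big(K\triangle(K-\tau(g,0))\big)=2\Pr[R_\sigma(x)\ne R_\sigma(x+\tau g)].$$

Let $a(x)=\sqrt{\mu_o}$ be the root's square-root vector on input $x$. It is periodic in $x$. By (2), its difference quotients in each coordinate direction have mean square norm at most $e^\varepsilon\pi^2$. Hence it has weak derivatives in $L^2$, with
$$\mathbb E\sum_t\|\nabla a_t\|^2\le e^\varepsilon\pi^2n.$$
Since $\sum_ta_t^2=1$, Cauchy–Schwarz gives
$$\mathbb E\sum_t\|\nabla(a_t^2)\|\le2\pi e^{\varepsilon/2}\sqrt n.\tag{6}$$

Fix $g$. The points $x$ for which $x$ and $x+\tau g$ lie in different cubes of the half-integer grid have measure $O(\tau)$. By Theorem 1, they contribute $O(\tau^2)$ to the disagreement probability. For all other $x$, use the first inequality in (3). Dividing by $\tau$ and letting $\tau\downarrow0$ gives
$$V_{(g,0)}\le2\,\mathbb E\sum_t|\langle\nabla(a_t^2),g\rangle|+O(\varepsilon)\|g\|_2.$$
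Average over $g$ and apply (5) and (6):
$$\operatorname{area}(K)\le4\pi e^{\varepsilon/2}\sqrt d+O(\varepsilon\sqrt d)+4r=(4\pi+o(1))\sqrt d.\qquad∎$$

## 7. Proof of Theorem 3

Let $\mu$ be the unknown mean. Put $\beta=\alpha d^{-1/p}/3$, and take
$$n=\big\lceil C\beta^{-2}\big(d/\rho^2+\log(1/\delta)\big)\big\rceil$$
samples, for a large constant $C$.

Compute the empirical mean $\bar X$ and the coordinatewise median-of-means estimate $G$. By the standard Chebyshev and Chernoff bounds, $\|G-\mu\|_\infty\le\beta/2$ except with probability $\min\{\delta,\rho/8\}$.

Clip each $\bar X_i$ to $[G_i-\beta,G_i+\beta]$, obtaining $\tilde X$. Output $\beta R_\sigma(\tilde X/\beta)$, using Theorem 1 with $\varepsilon=1$.

*Accuracy.* When $G$ is accurate, every coordinate has error at most $\beta/2+\beta+\beta<3\beta$. So the $\ell_p$ error is at most $\alpha$.

*Replicability.* Since $\mathbb E\|\bar X-\mu\|_2^2\le d/n$, we have $\|\bar X-\mu\|_2\le\beta/2$ except with probability $\rho/8$. Thus, except with probability $\rho/2$, clipping changes nothing in either of two runs. The unclipped means are rounded differently with probability at most
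$$\frac{2\pi e}\beta\,\mathbb E\|\bar X-\bar X'\|_2\le\frac{2\pi e}\beta\sqrt{\frac{2d}n}\le\frac\rho2.$$

*Time.* The cost is $O(nd)+d^{1+o(1)}$, which is $O(nd)$ because $n\ge d$. ∎

## 8. Finite precision

**Proposition 11.** For each $x$ and $0<\delta<\frac12$, working to $L\log(1/\delta)$ fractional bits computes $R_\sigma(x)$ correctly with probability at least $1-\delta$ over $\sigma$.

*Proof.* Always list both labels at each leaf. For small $\gamma>0$, call the exact run *good* if:

1. every table entry read is at distance at least $\gamma$ from the multiples of $1/N$;
2. consecutive scores among the $k+2$ smallest in each sparsifier, and among the two smallest in each race, have ratio at least $1+\gamma$.

For a Poisson process, $\Pr[s_j/s_{j+1}\le u]=u^j$. Discarding later arrivals of a label can only enlarge the last gap in question. So a run fails to be good with probability at most $N^{O(1)}\gamma$. Choose $\gamma=\delta/N^{C}$ for a large constant $C$.

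In a good run, every exponential lies in $[\gamma,\ln(1/\gamma)]$. Compute with reciprocal scores, so that small weights never appear as denominators.

Some label has $c_v(t)\ge k^{-2}$. Hence the $k+1$ largest reciprocal scores are at least $1/(k^2(k+1)\ln(1/\gamma))$. Every selected label has $c_v$-mass at least $\gamma$ times this. Also $Z\ge(\gamma/2B)^2$.

Thus all denominators, and all gaps that decide a selection, are at least $\gamma^{O(1)}$. Since $f$ has slopes of size $B^{O(1)}$, each level of the tree multiplies absolute errors by at most $\gamma^{-O(1)}$. Evaluating a table loses $O(m\log M)$ bits. Therefore $O(m\log M+H\log(1/\gamma))$ bits reproduce every selection. ∎

Consequently, the estimator of Theorem 3 runs in polynomial time on a Turing machine with finitely many random bits. The tile of Theorem 2 can be located in $d^{1+o(1)}\operatorname{polylog}(1/\delta)$ bit operations for all but a $\delta$ fraction of the points of a unit cube.

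## References

* [A+] T. Ahle, M. Kapralov, J. Knudsen, R. Pagh, A. Velingker, D. Woodruff, A. Zandieh. Oblivious sketching of high-degree polynomial kernels. SODA 2020.
* [AFP] L. Ambrosio, N. Fusco, D. Pallara. *Functions of Bounded Variation and Free Discontinuity Problems*, Chapter 3. Oxford, 2000.
* [AS] O. Angel, Y. Spinka. Pairwise optimal coupling of multiple random variables. 2019.
* [CK] E. Cohen, H. Kaplan. Summarizing data using bottom-k sketches. PODC 2007.
* [HIKLY] M. Hopkins, R. Impagliazzo, D. Kane, S. Liu, C. Ye. Replicability in high dimensional statistics. FOCS 2024; arXiv:2406.02628.
* [ILPS] R. Impagliazzo, R. Lei, T. Pitassi, J. Sorrell. Reproducibility in learning. STOC 2022.
* [KORW] G. Kindler, R. O'Donnell, A. Rao, A. Wigderson. Spherical cubes and rounding in high dimensions. FOCS 2008. See also Comm. ACM 55(10), 2012.
* [L+] F. Lindsten et al. Divide-and-conquer with sequential Monte Carlo. arXiv:1406.4993.
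* [M] D. Micciancio. Almost perfect lattices, the covering radius problem, and applications to Ajtai's connection factor. SIAM J. Comput. 34, 2004.
* [NR] A. Naor, O. Regev. An integer parallelotope with small surface area. arXiv:2301.02862.
* [NS] M. Novaga, L. Song. Asymptotic isoperimetry for parallelohedra. arXiv:2611.34898.
* [R] R. Raz. A counterexample to strong parallel repetition. FOCS 2008.
* [SW] W. Swartworth, D. Woodruff. Fast sampling based sketches for tensors. 2024.
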